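# Stable tame isomorphism versus homotopy equivalence of Chekanov–Eliashberg algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chekanov's invariant of a Legendrian knot is a differential graded algebra (DGA) up to stable tame isomorphism. We compare this relation with its two natural weakenings. First, we construct arbitrarily large families of Legendrian knots in $\mathbb R^3$, with the same classical invariants, whose DGAs are homotopy equivalent but pairwise not stably isomorphic. Second, we prove that stably isomorphic DGAs are always stable tame isomorphic. Both proofs use mapping cylinders of DGAs.

## 1. Introduction

For finitely generated semifree DGAs with triangular differential,

$$\text{stable tame isomorphic}\ \Longrightarrow\ \text{stably isomorphic}\ \Longrightarrow\ \text{homotopy equivalent}.$$

Legendrian isotopic knots have stable tame isomorphic DGAs [Ch, ENS]. We answer two basic questions about this relation. Does it distinguish knots that the classical invariants and the homotopy type of the DGA cannot? Does tameness matter?

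**Previous results.** Etnyre and Ng point out that quasi-isomorphism does not imply stable tame isomorphism [EN, Remark 3.13]. For example, stabilized knots have acyclic DGAs, while the stable tame class remembers $tb$. Dimitroglou Rizell proved that, over a field, the signed count of generators is the only invariant of an acyclic DGA [DR, Corollary 2.2]. Such examples therefore detect only classical invariants. He also raises the question of non-tame DGA isomorphisms. Free algebras do have wild automorphisms in characteristic zero [Um].

Manolescu and Rozenblyum proved that stable tame isomorphism and quasi-isomorphism are both undecidable, using examples on which the two agree [MR]. Torsion invariants have been studied for generating families [AI] and Fukaya categories [Ki], where they come from the fundamental group of a base or ambient manifold. I know of no earlier answer to either question above.

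**New results.** The DGA of a knot has three usual versions: over $\mathbb F_2$ with $t=1$, over $\mathbb Z[t^{\pm1}]$ with $t$ central, and the fully noncommutative version over $\mathbb Z$ [EN].

**Theorem A.** *There are Legendrian knots $\Lambda_{m,n}\subset\mathbb R^3$, for $m\ge1$ and $n\ge0$, with $tb=1$ and $rot=0$, whose smooth type depends only on $m+n$. In each of the three versions:*

1. *The $\mathbb Z$-graded DGAs of all the $\Lambda_{m,n}$ are homotopy equivalent, and are not acyclic.*
2. *If $m-n\ne m'-n'$, the DGAs of $\Lambda_{m,n}$ and $\Lambda_{m',n'}$ are not stably isomorphic.*

Fixing $m+n$ gives $m+n$ knots with the same classical invariants and the same DGA homotopy type, all distinguished by Chekanov's invariant.

**Theorem B.** *Let $\varphi:A\to B$ be an isomorphism of finite DGAs, in the sense of §2. Then there is a tame isomorphism $\psi:A*S\to B*S'$ of stabilizations such that the composite*
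$$A\hookrightarrow A*S\xrightarrow{\ \psi\ }B*S'\twoheadrightarrow B$$
*equals $\varphi$. In particular, stably isomorphic finite DGAs are stable tame isomorphic.*

Theorem B holds over any field, over $\mathbb Z$, and with a central or noncentral variable $t$ of degree zero. It does not assert that $\varphi*\mathrm{id}$ is tame. It follows from Theorem C in §3, which shows that the obstruction to stable tame triviality of a deformation retraction is linear.

**Method.** Pan and Rutherford [PR] study immersed Lagrangian cobordisms by encoding a DGA map in the differential of a mapping cylinder, so that homotopies become tame isomorphisms. We apply this idea to cones and suspensions to prove Theorem B. For Theorem A we take the Reidemeister torsion of the cylinder of two augmentations. The proof of Theorem A, in §§5–8, is independent of §§3–4.

## 2. Cylinders

Fix one of the following coefficient systems:

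* $K=k$ is a field, $\mathbb Z$, or $\mathbb Z[t^{\pm1}]$;
* $k=\mathbb Z$ and $K=\mathbb Z[t^{\pm1}]$.

DGAs are $k$-algebras under $K$, and $K$ need not be central. They are graded by $\mathbb Z/\rho$, where $\rho\ge0$ is even, or arbitrary in characteristic two. The ring $K$ consists of cycles of degree zero. (For a knot with nonzero rotation number and coefficients involving $t$, reduce the grading modulo $2\,rot$.) Maps fix $K$, and derivations vanish on $K$.

An *extension* of a DGA $A$ is a DGA
$$B=A\langle X\rangle=A*_kk\langle X\rangle,\qquad X=\{x_1,\dots,x_s\},$$
with homogeneous generators satisfying $\partial x_i\in A\langle x_1,\dots,x_{i-1}\rangle$. A *finite DGA* is an extension of $K$. Chekanov–Eliashberg DGAs are finite, by the action filtration. A *stabilization* $B*S$ adjoins finitely many pairs $y,z$ with $\partial y=z$. Its inclusion and projection are homotopy inverse [PR, §2.2].

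An *elementary automorphism over $A$* fixes $A$ and all generators except one $x\in X$. It sends $x$ to a homogeneous element $uxv+w$, where $u,v\in K^\times$ and $w$ does not involve $x$. A DGA isomorphism is *tame over $A$* if it is a composite of these and a degree-preserving relabelling. In particular, triangular substitutions $x_i\mapsto\pm x_i+w_i$, with $w_i\in A\langle x_1,\dots,x_{i-1}\rangle$, are tame.

Write $B\sim_AB'$ if some stabilizations of $B$ and $B'$ are tamely isomorphic over $A$. This equivalence relation is compatible with free products over $A$. The relation $\sim_K$ is stable tame isomorphism.

For DGA maps $f,g$, an *$(f,g)$-derivation* of degree one satisfies
$$H(ab)=H(a)g(b)+(-1)^{|a|}f(a)H(b).$$
It is a *homotopy* if $f-g=\partial H+H\partial$. It suffices to check this equation on generators.

**The cylinder.** Let $B=A\langle X\rangle$, and let $f,g:B\to C$ agree on $A$. Put $C[f,g]=C\langle\hat X\rangle$, where $|\hat x|=|x|+1$. Let $\Gamma:B\to C[f,g]$ be the $(f,g)$-derivation with $\Gamma|_A=0$ and $\Gamma x=\hat x$. Define
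$$\partial\hat x=f(x)-g(x)-\Gamma(\partial x).\tag{1}$$
Then $f-g=\partial\Gamma+\Gamma\partial$ on generators, hence everywhere. Consequently $\partial^2\hat x=\Gamma(\partial^2x)=0$. This is a relative form of the mapping cylinder in [PR, §2], which goes back to [BL].

For a map $f:A\to C$ and an extension $B=A\langle X\rangle$, write $f_*B=C\langle X\rangle$ for the extension obtained by applying $f$ to the coefficients of each $\partial x$. The next lemma is a form of the gluing lemma of [PR, §3.2].

**Lemma 1.** *If $f,g:A\to C$ are homotopic, then $f_*B$ and $g_*B$ are tamely isomorphic over $C$.*

*Proof.* Let $H$ be the homotopy and $\bar g:B\to g_*B$ the canonical map. Inductively extend $f$ to $F:B\to g_*B$, and $H$ to an $(F,\bar g)$-derivation, by
$$H(x)=0,\qquad F(x)=x+H(\partial x).$$
The homotopy equation holds on $x$. Applied to $\partial x$, it gives
$$\partial F(x)=\bar g(\partial x)+\partial H(\partial x)=F(\partial x).$$
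So $F$ induces a DGA map $f_*B\to g_*B$, and this map is a triangular substitution. ∎

**Lemma 2.** *Let $B$ be an extension of $A$, let $h:B\to R$ be a DGA map, and let $p:C\to R$ be a surjective quasi-isomorphism. Every lift of $h|_A$ through $p$ extends to a lift of $h$. Any two such extensions are homotopic.*

*Proof.* The ideal $\ker p$ is acyclic. Suppose a lift $f$ is defined on the generators preceding $x$. Choose $c$ with $p(c)=h(x)$. The cycle $f(\partial x)-\partial c$ lies in $\ker p$, so it equals $\partial c'$ with $c'\in\ker p$. Set $f(x)=c+c'$.

For two lifts $f,g$, inductively choose $H(x)\in\ker p$ bounding the cycle $f(x)-g(x)-H(\partial x)$. ∎

## 3. The obstruction is linear

Let $B=A\langle X\rangle$ and let $r:B\to A$ be a DGA retraction. Let $M(B,r)$ be the free $A$-bimodule on symbols $Dx$ of degree $|x|+1$. Extend $D$ to an $(r,r)$-derivation $B\to M(B,r)$ vanishing on $A$, and put $\partial Dx=-D\partial x$. By (1), the cylinder $A[r,r]$ is the tensor algebra $T_AM(B,r)$.

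We will use the following *chain rule*. If $\varphi:B\to B'$ is a graded algebra map over $A$ with $r'\varphi=r$, then $Dx\mapsto D\varphi(x)$ defines a bimodule map $\varphi_*$ with $\varphi_*D=D\varphi$. This construction is functorial, and $\varphi_*$ is a chain map when $\varphi$ is.

An *elementary change* of a homogeneous bimodule basis replaces one element $e$ by $uev+w$. Here $u,v\in K^\times$, and $w$ is a bimodule combination of the other basis elements, of the same degree as $e$. A based dg bimodule is *standard* if its basis consists of pairs $e,e'$ with $\partial e=e'$. It is *simple* if its direct sum with some standard bimodule can be made standard by elementary changes.

**Theorem C.** *Suppose the retraction $r:B\to A$ is a quasi-isomorphism. Then*
$$B*_AT_AM(B,r)\ \sim_A\ A.\tag{2}$$
*Moreover, $B\sim_AA$ if and only if $M(B,r)$ is simple.*

*Proof.* Let $\iota:A\to B$ be the inclusion. Consider the cone $E=B[\mathrm{id},\iota r]$, in which
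$$\partial\hat x=x-r(x)-\Gamma(\partial x).$$
In the order $x_1,\hat x_1,x_2,\hat x_2,\dots$, replacing each $x_i$ by $\partial\hat x_i$ is a triangular substitution. Hence $E\sim_AA$.

The maps $\mathrm{id}$ and $\iota r$ both lift $r$ through $r$, so they are homotopic by Lemma 2. Apply Lemma 1 to $E$, viewed as an extension of $B$. It shows that $E$ is tamely isomorphic over $B$ to $(\iota r)_*E$. In the latter, the terms $x$ and $r(x)$ cancel, and $\Gamma$ becomes an $(r,r)$-derivation. Thus
$$(\iota r)_*E=B*_AA[r,r],$$
which proves (2).

The functor $T_A$ turns standard summands into stabilizations, and elementary changes into elementary automorphisms. So if $M(B,r)$ is simple, then $T_AM(B,r)\sim_AA$, and (2) gives $B\sim_AA$.

Conversely, let $\varphi:B*S\to A*S'$ be tame over $A$. Extend $r$ by zero on the new generators. Then $M(B*S,r)$ is the sum of $M(B,r)$ and a standard bimodule, while $M(A*S',r\varphi^{-1})$ is standard, in both cases up to signs of basis elements. By the chain rule, each elementary factor of $\varphi$ induces an elementary change. Hence $M(B,r)$ is simple. ∎

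Equation (2) is modelled on the fact that suspension acts as $-1$ in Waldhausen's $K$-theory [W2].

## 4. Tameness is redundant

We need a graded version of the vanishing of Nil terms for tensor algebras. The proof follows the classical method of [BHS] and [W1].

**Lemma 3.** *Let $A=K\langle X\rangle$ with $X$ finite. Any two finite homogeneous bases of a free graded $A$-bimodule are related by elementary changes, after adjoining the same finite set of new basis elements to both.*

*Proof.* For a graded ring $R$, let $K_1^{gr}(R)$ be $K_1$ of the category of finitely generated graded projective right modules and degree-zero maps. By the Whitehead lemma, an automorphism of a graded free module has class zero exactly when it is stably a product of homogeneous elementary matrices.

*Claim. Suppose $R$ is right coherent of finite right global dimension. Let $W$ be a graded $R$-bimodule, free on each side, and put $E=T_RW$. Then $K_1^{gr}(R)\to K_1^{gr}(E)$ is onto.*

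Let $J$ be an automorphism of $P\otimes_RE$, with $P$ graded free of finite rank. Write $J=J_0+\dots+J_s$ by tensor length. The matrix $J_0$ is invertible over $R$, so we may assume $J_0=1$.

If $s\ge2$, factor $J_s=\alpha\beta$ through a finitely generated graded free module, with $\alpha$ of length $s-1$ and $\beta$ of length one. Then
$$\begin{pmatrix}1&\alpha\\0&1\end{pmatrix}
\begin{pmatrix}J&0\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-\beta&1\end{pmatrix}
=\begin{pmatrix}J-\alpha\beta&\alpha\\-\beta&1\end{pmatrix}$$
has smaller length. This is Higman's trick. We may therefore assume $J=1-\nu$ with $\nu$ of length one. The length-$l$ part of $J^{-1}$ is $\nu^l$, so $\nu$ is nilpotent.

The graded submodules
$$P_l=\ker\big(\nu^l:P\to P\otimes_RW^{\otimes l}\big)$$
form a finite filtration of $P$. Each $P/P_l$ is a finitely generated submodule of a free module. By coherence, all $P_l$ and $P_l/P_{l-1}$ are finitely presented. They therefore have finite resolutions by finitely generated graded projectives. The same holds after tensoring with the flat $R$-module $E$.

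Flatness of $W$ gives $\nu(P_l)\subset P_{l-1}\otimes_RW$. Thus $J$ preserves the filtration $P_l\otimes_RE$ and acts as the identity on its quotients. By the resolution theorem [Q, §4], $K_1^{gr}(E)$ can be computed in the exact category of graded modules having such finite resolutions. Classes of automorphisms are additive in short exact sequences, so $[J]=0$. This proves the claim.

Now consider
$$K\otimes_kK\ \subset\ K\otimes_kA\ \subset\ A^{op}\otimes_kA.$$
Word length exhibits each ring as a tensor algebra over its predecessor, on a bimodule free on each side.

The first ring is a field, $\mathbb Z$, or a Laurent polynomial ring over $\mathbb Z$. The second is a free product, over the commutative Noetherian ring $K\otimes1$, of finitely many one-variable polynomial or Laurent polynomial rings. Such free products are coherent [CLL]. Its global dimension is at most $\operatorname{gldim}K+1$, because the kernel of its multiplication map over $K\otimes 1$ is a free bimodule.

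The claim therefore applies twice. By [BHS], $K_1(K\otimes_kK)$ consists of the units $u\otimes v$ with $u,v\in K^\times$. So $K_1^{gr}(A^{op}\otimes_kA)$ is generated by the changes $e\mapsto uev$.

Finally, two bases have equally many elements in each degree, as one sees by setting $X=0$. Apply the preceding conclusion to their transition matrix. ∎

**Proof of Theorem B.** Write $A=K\langle X\rangle$ and $B=K\langle Y\rangle$. Form the mapping cylinder
$$C=K\langle X,Y,\hat X\rangle,\qquad \partial\hat x=\varphi(x)-x-\Gamma(\partial x).$$
It is an extension of both $A$ and $B$.

Replacing each $x$ by $\partial\hat x$ identifies $C$, tamely over $B$, with a stabilization of $B$. The resulting projection $p:C\to B$ kills $\hat x$ and $\partial\hat x$, so $p|_A=\varphi$. Since $p$ and $\varphi$ are quasi-isomorphisms, so is the inclusion $A\to C$.

Define a DGA retraction $r:C\to A$ by $r|_B=\varphi^{-1}$ and $r(\hat x)=0$. It is also a quasi-isomorphism. The bimodule $M(C,r)$ has basis $\{Dy\}\cup\{D\hat x\}$, and
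$$\partial(D\hat x)=-D\varphi(x)+D\Gamma(\partial x).\tag{3}$$
Every word in $\Gamma(\partial x)$ contains exactly one hatted letter, which $r$ kills. So the last term of (3) is a bimodule combination of elements $D\hat x'$.

Since $\varphi$ is an isomorphism, the chain rule shows that $\{D\varphi(x)\}$ is a basis of the sub-bimodule spanned by $\{Dy\}$. Add a standard bimodule to supply the extra basis elements required by Lemma 3. Elementary changes then replace $\{Dy\}$ by $\{D\varphi(x)\}$. By (3), further elementary changes replace each $D\varphi(x)$ by $\partial(D\hat x)$. The resulting basis is standard.

Thus $M(C,r)$ is simple. Theorem C gives a tame isomorphism $A*S\to C*S''$ fixing $A$. Compose it with the tame identification of $C*S''$ with a stabilization of $B$. The result is $\psi$, and the induced map $A\to B$ is $p|_A=\varphi$. ∎

## 5. The torsion of a cylinder

Let $A=\mathbb F_2\langle X\rangle$ be a $\mathbb Z$-graded finite DGA. Let $\varepsilon:A\to\mathbb F_2$ be a *2-graded augmentation*: a unital algebra map that kills boundaries and odd-degree elements. Put $\mathbb F=\mathbb F_2(\lambda)$. A second augmentation $A\to\mathbb F$ is given on homogeneous elements by
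$$\varepsilon_\lambda(w)=\lambda^{|w|}\varepsilon(w).$$

Take the part of the cylinder of $(\varepsilon,\varepsilon_\lambda)$ of length at most one, with $\mathbb F$ central:
$$C(A,\varepsilon)=\mathbb F\mathbf 1\oplus\bigoplus_{x\in X}\mathbb F\hat x,\qquad
d\mathbf 1=0,\qquad d\hat x=(\varepsilon(x)+\varepsilon_\lambda(x))\mathbf 1+\Gamma(\partial x).$$
Here $\Gamma x=\hat x$ and $\Gamma(ab)=\Gamma(a)\varepsilon_\lambda(b)+\varepsilon(a)\Gamma(b)$. This is a based $\mathbb Z/2$-graded complex $C_0\oplus C_1$, with $\mathbf 1$ even and $\hat x$ of parity $|x|+1$.

If it is acyclic, choose families $U_i\subset C_i$ that $d$ maps bijectively to bases of $dC_i$. Its Reidemeister torsion is
$$\tau(A,\varepsilon)=\frac{\det(dU_1,U_0)}{\det(dU_0,U_1)}\in\mathbb F^\times,$$
where determinants are taken in the given bases. Changing $U_i$ multiplies both determinants by the same factor. There is no sign ambiguity in characteristic two.

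Let $\mathcal T(A)$ be the set of these torsions, over all $\varepsilon$ for which the complex is acyclic.

**Lemma 4.** *The set $\mathcal T(A)$ is invariant under stable isomorphism.*

*Proof.* Consider a stabilization with $\partial y=z$. Every augmentation extends to it, and every extension kills $z$. Replacing $\hat z$ by $d\hat y\in\hat z+\mathbb F\mathbf 1$ has determinant one. It splits off an acyclic summand of torsion one.

Now let $\varphi:A\to B=\mathbb F_2\langle Y\rangle$ be an isomorphism, and $\varepsilon$ an augmentation of $B$. Since $\varphi$ is graded, $(\varepsilon\varphi)_\lambda=\varepsilon_\lambda\varphi$. So $\mathbf 1\mapsto\mathbf 1$ and $\hat x\mapsto\Gamma\varphi(x)$ define a chain map $C(A,\varepsilon\varphi)\to C(B,\varepsilon)$.

To find its determinants, replace $\varepsilon(y)$ and $\varepsilon_\lambda(y)$ by independent commuting indeterminates, for each even $y\in Y$. By the chain rule for $\varphi$ and $\varphi^{-1}$, the even and odd blocks are invertible over the resulting polynomial ring over $\mathbb F_2$. Its only unit is $1$. After specializing, the chain map has determinant one in each parity. It is therefore an isomorphism preserving torsion. ∎

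## 6. The knots and their DGAs

Read a front from left to right, numbering strands from the top. Let $\mathsf L_p$, $\mathsf X_p$ and $\mathsf R_p$ denote a left cusp, a crossing and a right cusp on strands $p,p+1$. Define four-strand tangles
$$\mathsf S=\mathsf L_3\mathsf X_2\mathsf R_1,\qquad
\mathsf Z=\mathsf L_1\mathsf X_2\mathsf R_3,\qquad
\mathsf T=\mathsf X_2\mathsf X_1\mathsf X_1\mathsf X_2.$$
The first two are the half twists used for twist knots in [ENV]. Set
$$\Lambda_{m,n}=\mathsf L_1\mathsf L_3\ \mathsf X_2\ \mathsf T\,\mathsf S^2\ \mathsf X_2\ \mathsf S^{2m}\mathsf Z^{2n}\ \mathsf X_2\ \mathsf R_1\mathsf R_1,$$
and put $\delta=2(m-n)$ and $N=2+2m+2n$.

Label the generators from left to right as follows:

* the three displayed crossings are $a,a',a''$;
* the crossings of $\mathsf T$ are $q_1,\dots,q_4$;
* the $l$-th tangle of type $\mathsf S$ or $\mathsf Z$ has crossing $b_l$ and right cusp $c_l$, for $1\le l\le N$;
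* the last two right cusps are $e_1,e_2$.

### Classical invariants

Smoothly, $\mathsf S$ and $\mathsf Z$ are the same half twist of the top two strands. In both, the strand from lower left to upper right passes over. So the smooth type depends only on $m+n$. The tangles $\mathsf T,\mathsf S^2,\mathsf Z^2$ induce the identity permutation, and deleting them leaves a trefoil. Hence $\Lambda_{m,n}$ is a knot.

On the Maslov potentials of the top two strands, $\mathsf S$ acts by $(u,v)\mapsto(v,u-2)$ and $\mathsf Z$ acts by $(u,v)\mapsto(v+2,u)$. Start with potentials $(\delta+1,\delta,0,-1)$. Just after $a$, $a'$ and $a''$ they are, respectively,
$$(\delta+1,0,\delta,-1),\qquad(\delta-1,\delta,-2,-1),\qquad(-1,-2,0,-1).$$
These close up at the last two cusps, so $rot=0$. The degrees are
$$|a|=|b_2|=|q_4|=\delta,\qquad |b_1|=|q_1|=-\delta,\qquad |a'|=-\delta-2,\qquad |a''|=2,$$
$$|b_l|=2(-1)^{l+1}\ \ (l\ge3),\qquad |q_3|=-1,\qquad |q_2|=|c_l|=|e_1|=|e_2|=1.$$
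There are $N+5$ even generators and $N+4$ odd ones, so $tb=1$.

### The differential

Use Ng's resolution [Ng], in which a right cusp becomes a crossing followed by a loop. Put the base point on the loop at $e_2$, and orient the knot so that this loop contributes $t$. We first list disks without signs.

Apart from the loops, each disk has a unique locally rightmost point, its positive corner [Ng, §2.2]. Disks can therefore be enumerated from left to right, as in [Si]. On a vertical line, let $w_{ij}$, for $i<j$, be the sum of the words of the partial disks to its left that end on the segment between strands $i$ and $j$. Words are read counterclockwise. Using the old strand numbers, and writing primes for new values, the rules are:

* A left cusp inserts $w_{p,p+1}=1$. All other entries involving the new strands are zero.
* At a crossing $q$, we have $\partial q=w_{p,p+1}$ and $w'_{p,p+1}=0$. For $i<p$ and $j>p+1$,
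$$w'_{ip}=w_{i,p+1}+w_{ip}q,\quad w'_{i,p+1}=w_{ip},\quad
w'_{pj}=w_{p+1,j},\quad w'_{p+1,j}=w_{pj}+qw_{p+1,j}.$$
* At a right cusp $c$, we have $\partial c=1+w_{p,p+1}$, with $t$ replacing $1$ at $e_2$. For $i<p$ and $j>p+1$,
$$w'_{ij}=w_{ij}+(w_{i,p+1}+w_{ip}c)(w_{pj}+cw_{p+1,j}).$$

Other entries are unchanged. The crossing rule says that a boundary arc either continues or turns a convex corner. The cusp rule applies the crossing rule and then lets two partial disks join around the outside of the loop.

On four strands, record the state $(w_{12},w_{13},w_{14},w_{23},w_{24},w_{34})$. Through the first five crossings it evolves as follows.

| After | Differential | State |
|---|---|---|
| $\mathsf L_1\mathsf L_3$ | | $(1,0,0,0,0,1)$ |
| $a$ | $0$ | $(a,1,0,0,1,a)$ |
| $q_1$ | $0$ | $(1+aq_1,\ a,\ 0,\ 0,\ a,\ 1+q_1a)$ |
| $q_2$ | $1+aq_1$ | $(0,\ 0,\ a,\ a,\ q_2a,\ 1+q_1a)$ |
| $q_3$ | $0$ | $(0,\ a,\ q_2a,\ q_3a,\ a+q_3q_2a,\ 1+q_1a)$ |
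| $q_4$ | $q_3a$ | $(a,\ 0,\ q_2a,\ 0,\ 1+q_1a,\ v)$ |

Here
$$v=a+q_3q_2a+q_4(1+q_1a).$$

By the same rules, a tangle $\mathsf S$ with generators $b,c$ has $\partial b=0$ and $\partial c=1+w_{12}b$. Its outgoing state is $(b,w_{23},w_{24},0,0,w_{34})$. Thus $\mathsf S^2$ kills the four middle entries and preserves the last.

When the four middle entries vanish, a tangle $\mathsf Z$ has $\partial b=0$ and $\partial c=1+bw_{12}$. Its outgoing state is $(b,0,0,0,0,w_{34})$.

So the state just before $a'$ is $(b_2,0,0,0,0,v)$, and just before $a''$ it is $(b_N,0,0,0,0,a'v)$. The nonzero differentials are
$$\begin{aligned}
\partial q_2&=1+aq_1,&\partial q_4&=q_3a,\\
\partial c_1&=1+ab_1,&\partial c_2&=1+b_1b_2,\\
\partial c_3&=1+b_2a'b_3,&&\\
\partial c_l&=1+b_{l-1}b_l&&(4\le l\le 2m+2),\\
\partial c_l&=1+b_lb_{l-1}&&(2m+3\le l\le N),\\
\partial e_1&=1+b_Na'',&\partial e_2&=t+a''a'v.
\end{aligned}\tag{4}$$
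No terms were cancelled in this enumeration. Over $\mathbb Z$ the differential therefore has exactly these monomials, each with coefficient $\pm1$.

## 7. Proof of Theorem A(2)

A stable isomorphism in either integral version reduces to one over $\mathbb F_2$ with $t=1$. By Lemma 4, it suffices to prove the following for that version.

**Proposition 5.** *The DGA $A$ of $\Lambda_{m,n}$ has $\mathcal T(A)=\{\lambda^{2(m-n)}\}$.*

*Proof.* By (4), there are two 2-graded augmentations. Each sends $a,a',a'',q_1$ and all $b_l$ to $1$, and the value on $q_4$ is arbitrary. Fix either one. Put $\mu=\lambda^\delta$ and
$$U_1=(\hat a'',\hat q_4),\qquad U_0=(\hat q_2,\hat c_1,\dots,\hat c_N,\hat e_1,\hat e_2).$$
We have $d\hat a''=(1+\lambda^2)\mathbf 1$ and $d\hat q_4\in\mu\hat q_3+\mathbb F\mathbf 1$. Hence
$$\det(dU_1,U_0)=\mu(1+\lambda^2).\tag{5}$$

For the other determinant, work modulo $U_1$. Then
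$$\begin{aligned}
d\hat q_2&=\hat q_1+\mu^{-1}\hat a,&
d\hat c_1&=\hat b_1+\mu^{-1}\hat a,\\
d\hat c_2&=\hat b_2+\mu\hat b_1,&
d\hat c_3&=\hat b_3+\mu^{-1}\hat b_2+\lambda^2\hat a',\\
d\hat e_1&=\lambda^2\hat b_N,&
d\hat e_2&=\hat a+\mu\hat a'+\varepsilon(q_4)\,\mu\,d\hat q_2.
\end{aligned}$$
For $l\ge4$,
$$d\hat c_l=\kappa_l\big(\hat b_l+\lambda^{|b_l|}\hat b_{l-1}\big),$$
where $\kappa_l=1$ at an $\mathsf S$ and $\kappa_l=\lambda^{-|b_l|}$ at a $\mathsf Z$. The degrees alternate and the $2n$ tangles $\mathsf Z$ are consecutive, so $\prod\kappa_l=1$.

Use $d\hat q_2,d\hat c_1,\dots,d\hat c_N$ to eliminate $\hat q_1,\hat b_1,\dots,\hat b_N$. This block is triangular with determinant one. The elimination gives
$$\hat b_2\equiv\hat a,\qquad \hat b_3\equiv\mu^{-1}\hat a+\lambda^2\hat a',\qquad \hat b_N\equiv\lambda^{-2}\hat b_3.$$
The remaining two rows, in the basis $\hat a,\hat a'$, give
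$$\det(dU_0,U_1)=\det\begin{pmatrix}\mu^{-1}&\lambda^2\\1&\mu\end{pmatrix}=1+\lambda^2.\tag{6}$$

Since (5) and (6) are nonzero, the ranks of $d$ on $C_1$ and $C_0$ are at least $2$ and $N+3$. Both spaces have dimension $N+5$. As $d^2=0$, the complex is acyclic and the families $U_i$ are admissible choices. The torsion is the quotient of (5) by (6), namely $\mu$. ∎

## 8. Proof of Theorem A(1)

In this section free products are over $\mathbb Z$, and all DGAs are free as abelian groups.

**Lemma 6.** *Let $h:B\to B'$ be a quasi-isomorphism.*

*(a) For every extension $E$ of $B$, the map $E\to h_*E$ is a quasi-isomorphism.*

*(b) Suppose $B'$ has a 2-graded augmentation to $\mathbb Z$. Let $R$ be an evenly graded group ring with zero differential. Then $h*\mathrm{id}:B*R\to B'*R$ is a quasi-isomorphism.*

*Proof.* For (a), adjoin one generator at a time and filter by its number of occurrences. The maps on graded pieces are shifts of tensor powers of $h$. These are quasi-isomorphisms by the Künneth theorem.

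For (b), pull the augmentation back to $B$. As a $\mathbb Z/2$-graded complex, each free product is the direct sum of $\mathbb Z$ and the alternating tensor products of the two augmentation ideals. Apply the Künneth theorem again. ∎

The next lemma is a standard fact about derived localization. We include a direct proof.

**Lemma 7.** *Let $I=\mathbb Z\langle x,b,y,c,c'\rangle$, where $x,b,y$ are even cycles and*
$$\partial c=1-xb,\qquad\partial c'=1-by.$$
*The map $h:I\to L=\mathbb Z[b^{\pm1}]$ given by $x,y\mapsto b^{-1}$ and $c,c'\mapsto0$ is a quasi-isomorphism.*

*Proof.* The class of $b$ has a left and a right inverse in $H(I)$. So right multiplication by $b$ is a quasi-isomorphism of $I$. The complex $I\otimes_{\mathbb Z[b]}L$ is the direct limit of copies of $I$ under this map. Hence $I\to I\otimes_{\mathbb Z[b]}L$ is a quasi-isomorphism.

It remains to show that the surjection $I\otimes_{\mathbb Z[b]}L\to L$ has acyclic kernel. Let $V$ be the span of $x,y,c,c'$. Splitting a word at its last letter from $V$ gives
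$$I\otimes_{\mathbb Z[b]}L=L\oplus(I\otimes V\otimes L).$$
By induction on the number of such letters, the kernel is identified with $I\otimes V\otimes L$ through the elements
$$w[z]l=wz\otimes l-w\otimes h(z)l.$$
Apart from the term that differentiates $w$, the differential is
$$w[c]l\longmapsto\pm\,w[x](bl),\qquad w[c']l\longmapsto\pm\,(wb)[y]l.$$
The kernel is thus a sum of two shifted mapping cones on $I\otimes L$. One is the cone of multiplication by $b$ on $L$, and the other is the cone of right multiplication by $b$ on $I$. Both are acyclic. ∎

**Corollary 8.** *Let $U=\mathbb Z[s^{\pm1}]*\mathbb Z\langle e\rangle$ with $\partial e=s-1$. The map $U\to\mathbb Z$ given by $s\mapsto1$ and $e\mapsto0$ is a quasi-isomorphism.*

*Proof.* By Lemmas 6(a) and 7 with $b=s$, we may replace $U$ by $I\langle e\rangle$. This is an extension of $\mathbb Z\langle s,e\rangle$, which is isomorphic to a stabilization of $\mathbb Z$. By Lemma 6(a), we may set $s=1$ and $e=0$. What remains has $\partial c=1-x$ and $\partial c'=1-y$, and is again isomorphic to a stabilization of $\mathbb Z$. ∎

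Now let $A$ be the fully noncommutative DGA of $\Lambda_{m,n}$. By successively changing signs of generators, we may assume that each expression $1+w$ in (4) reads $1-w$, that $\partial q_4=q_3a$, and that
$$\partial e_2=t-\eta\,a''a'\,(a+\text{terms containing }q_3\text{ or }q_4),\qquad\eta=\pm1.$$
Let $G$ be the free group on $\alpha,\beta$, with $|\alpha|=\delta$ and $|\beta|=-2$. We construct a quasi-isomorphism $p:A\to\mathbb ZG$ on increasing sub-DGAs. Lemma 6(a) is used whenever generators are adjoined.

**Step 1.** The generators $a,b_1,b_2,c_1,c_2$ span a copy of $I$. Lemma 7 gives a quasi-isomorphism to $\mathbb Z[\alpha^{\pm1}]$, with $a,b_2\mapsto\alpha$ and $b_1\mapsto\alpha^{-1}$.

**Step 2.** Adjoin $a',b_3,b_4,c_3,c_4$. Since $m\ge1$, their nonzero differentials are now
$$\partial c_3=1-\alpha a'b_3,\qquad \partial c_4=1-b_3b_4.$$
Replacing the free generator $a'$ by $\alpha a'$ identifies this DGA with $\mathbb Z[\alpha^{\pm1}]*I$. Lemmas 7 and 6(b) give a quasi-isomorphism to $\mathbb ZG$, with
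$$a'\mapsto\alpha^{-1}\beta,\qquad b_3\mapsto\beta^{-1},\qquad b_4\mapsto\beta.$$

**Step 3.** Successively adjoin the pairs
$$(x,y)=(q_1,q_2),\ (q_3,q_4),\ (b_5,c_5),\dots,(b_N,c_N),\ (a'',e_1).$$
At each stage, $\partial y$ has the form $1-gx$, $1-xg$ or $xg$, with $g\in G$. Replacing $x$ by $\partial y$ identifies the extension with a stabilization of $\mathbb ZG$. Project it to $\mathbb ZG$. This gives
$$q_1\mapsto\alpha^{-1},\qquad q_3,q_4\mapsto0,\qquad b_l\mapsto\beta^{(-1)^l}\ \ (l\ge3),\qquad a''\mapsto\beta^{-1}.$$

**Step 4.** Adjoin $t^{\pm1}$, using Lemma 6(b), and then $e_2$. Its differential is now
$$\partial e_2=t-\eta\gamma,\qquad\gamma=\beta^{-1}\alpha^{-1}\beta\alpha.$$
In the variables $s=\eta\gamma^{-1}t$ and $e=\eta\gamma^{-1}e_2$, this DGA is $\mathbb ZG*U$. Corollary 8 and Lemma 6(b) complete the construction of $p$. It is surjective, and $p(t)=\eta\gamma$.

Composing $p$ with $\alpha,\beta\mapsto1$ gives a 2-graded augmentation to $\mathbb Q$ with $t\mapsto\eta$. Leverson proved that every even-graded augmentation of a Legendrian knot to a field sends $t$ to $-1$ [Le, Theorem 1.1]. Hence $\eta=-1$.

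Finally, put $\alpha_0=\beta^{\delta/2}\alpha$. Then $\alpha_0,\beta$ freely generate $G$, and
$$|\alpha_0|=0,\qquad|\beta|=-2,\qquad p(t)=-\beta^{-1}\alpha_0^{-1}\beta\alpha_0.$$
Thus the graded ring $\mathbb ZG$, together with the image of $t$, is independent of $m$ and $n$.

Let $p:A\to\mathbb ZG$ and $p':A'\to\mathbb ZG$ be the maps for two of our knots. Apply Lemma 2 over $\mathbb Z[t^{\pm1}]$. It gives maps $f:A\to A'$ and $g:A'\to A$, fixing $t$, with $p'f=p$ and $pg=p'$. By the same lemma, $gf$ and $fg$ are homotopic to the identities, through homotopies vanishing on $t$.

These maps and homotopies preserve the ideal generated by commutators with $t$. They also preserve the ideal $(2,t-1)$. They therefore descend to the other two versions of the DGA. Each version has a 2-graded augmentation, so none is acyclic. This completes the proof of Theorem A. ∎
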